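\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{step}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bM}{\mathbb M}
\newcommand{\bS}{\mathbb S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

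\title[A local St{\o}rmer--Woronowicz theorem]{A local St{\o}rmer--Woronowicz theorem: exactness of the PPT criterion near the identity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a PPT operator $I+H$ on $\bC^m\otimes\bC^n$ is separable whenever $H$ and its partial transpose are bounded and both partial traces of $H^2$ are at most $c/\log^2(2mn)$. The bound is optimal up to the logarithm. We also prove a dimension-free separability criterion, and a formula which expresses every positive map as a decomposable map plus a remainder of Hilbert--Schmidt type. There are two applications. The number of positive maps on $\bM_n(\bC)$ needed to detect all robustly entangled states is $\exp(\Theta(n^4))$, which closes the gap left by the bound $\exp(cn^3/\log n)$ of Aubrun and Szarek. Secondly, all but a vanishing fraction of the absolutely PPT spectra on $\bC^n\otimes\bC^n$ are absolutely separable.
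\end{abstract}
\maketitle

\section{Introduction}
Positive maps between matrix algebras are dual to separable states, and the difficulty of describing either cone comes from nondecomposable maps. By the theorems of St{\o}rmer and Woronowicz \cite{St,Wo}, there are no such maps in dimensions $2\times2$ and $2\times 3$. There, a state is separable exactly when it has positive partial transpose (PPT) \cite{Pe,HHH}. In all larger dimensions this fails \cite{Ch,Wo}, and no semidefinite description of the separable states exists \cite{Fa}. Marciniak and Rutkowski \cite{MR} showed that even the merging of one completely positive and one completely copositive extremal map gives an exposed nondecomposable map. They proposed this as a step towards a general form of positive maps.

It is therefore natural to ask how much of the St{\o}rmer--Woronowicz theorem survives in high dimension. The PPT criterion is known to be exact for states of low rank \cite{HLVC} and for various symmetric families, but these are sets of measure zero. Gurvits and Barnum \cite{GB} proved that $I+H$ is separable when $\|H\|_\HS\le1$, but that ball contains no entangled state for the criterion to detect. In the other direction, Aubrun, Szarek and Ye \cite{ASY} found that random perturbations of the identity on $\bC^n\otimes\bC^n$ are PPT and entangled once $\|H\|_\HS$ is a large multiple of $\sqrt n$.

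Our main result (Theorem \ref{main}) says that, for perturbations which are bounded and evenly spread over both factors, the PPT criterion is exact almost up to this last scale. Namely, if $\|H\|,\|H^\Gamma\|\le M$, where $M\ge 1$, and
\[
\|\Tr_1H^2\|^{1/2},\ \|\Tr_2H^2\|^{1/2}\le \frac{c}{M\log(2mn)},
\]
then $I+H$ is separable if and only if it is PPT. No symmetry is assumed and no noise is added. Both $I+H$ and $I+H^\Gamma$ may have large kernels.

A simpler form of the argument gives two dimension-free statements. The operator $I+H$ is separable as soon as $\|H\|_\HS\max\{\|H\|,\|H^\Gamma\|\}$ is below an absolute constant (Theorem \ref{product}), and every positive map is decomposable up to a controlled remainder (Theorem \ref{form}).

We apply these results to two known problems. Aubrun and Szarek \cite{AS} proved that at least $\exp(cn^3/\log n)$ positive maps on $\bM_n(\bC)$ are needed to detect all robustly entangled states. We show that the true order is $\exp(\Theta(n^4))$ (Theorem \ref{number}). The second problem asks whether a state which stays PPT under all global unitaries also stays separable. Hildebrand \cite{Hi} described the absolutely PPT spectra, and Johnston \cite{Jo} gave a positive answer when one factor is a qubit. The other cases are open; see \cite{AJR} and the recent papers \cite{AKW,PH,Tran}. We do not settle the problem in full. We obtain a positive answer on a ball which contains asymptotically all absolutely PPT spectra (Theorem \ref{abs}).

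Section 2 contains the notation and some estimates for Gaussian polynomials. The dimension-free results are proved in Section 3, the main theorem in Section 4, and the applications in Section 5.

\section{Notations, definitions and preliminary results}
Let $\cK=\bC^m$ and $\cH=\bC^n$. By $\bS$ we denote the closed convex cone of separable operators on $\cK\otimes\cH$. We write $|\cdot|$ for the norm of a vector, $\|\cdot\|$ for the operator norm and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. The relation $a\lesssim b$ means that $a\le Cb$ with an absolute constant $C$.

Let $E=\sum e_ie_j^*\otimes E_{ij}$ be a Hermitian operator on a tensor product of two spaces. Its partial transpose is $E^\Gamma=\sum e_je_i^*\otimes E_{ij}$, and $\Tr_1,\Tr_2$ are the traces over the first and the second factor. Put
\[
u(E)=\max\{\|E\|,\|E^\Gamma\|\},\qquad r_k(E)=\|\Tr_kE^2\|^{1/2},\qquad \tn{E}=\max\{u(E),r_1(E)\}.
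\]
These are norms invariant under $\Gamma$. For instance, $r_1(E)^2=\sup_{|e|=1}\sum_{i,j}|E_{ij}e|^2$. The norm $u$ depends neither on the transposed factor nor on the basis.

An operator $\rho$ is PPT if $\rho\ge0$ and $\rho^\Gamma\ge0$. A map $\phi:B(\cK)\to B(\cH)$ is positive if and only if its Choi matrix $\cC_\phi=\sum e_ie_j^*\otimes\phi(e_ie_j^*)$ satisfies $\Tr\cC_\phi\rho\ge0$ on $\bS$. It is decomposable, i.e.\ a sum of a completely positive and a completely copositive map, if and only if this inequality holds for all PPT operators \cite{St2}.

\begin{lem}\label{gamma}
If $Q$ is Hermitian, then $\|Q^\Gamma\|\le\|\Tr_1|Q|\,\|$.
\end{lem}
\begin{proof}
For $Q\ge0$ write $Q_{ij}=R_i^*R_j$. If $\xi=\sum e_i\otimes\xi_i$, then
\[
|\la\xi,Q^\Gamma\xi\ra|=\Big|\sum_{i,j}\la R_i\xi_j,R_j\xi_i\ra\Big|\le\sum_{i,j}|R_i\xi_j|^2=\la\xi,(I\otimes\Tr_1Q)\xi\ra .
\]
In general, apply this to the positive and the negative part of $Q$.
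\end{proof}

Let $x$ be a standard complex Gaussian vector in $\cK$, so that $\bE xx^*=I$. Put $z=(x,\ov x)\in\bC^{2m}$, and define the index $\alpha'$ by $z_{\alpha'}=\ov{z_\alpha}$. Polynomials are always polynomials in $z$. For a random vector or operator, $\|\cdot\|_p$ is the $L^p$ norm of its length or of its operator norm, respectively.

We use two standard facts \cite{Ja} about a Hilbert space valued polynomial $f$ of degree at most $D$. The first is hypercontractivity, $\|f\|_8\le C_D\|f\|_2$. The second concerns the derivatives $c_\alpha=\partial/\partial z_\alpha$ and their adjoints in $L^2$:
\begin{equation}\label{ccr}
z_\alpha=c_\alpha^*+c_{\alpha'},\qquad c_\alpha c_\beta^*-c_\beta^*c_\alpha=\delta_{\alpha\beta},\qquad\sum_\alpha\|c_\alpha f\|_2^2\le D\|f\|_2^2 .
\end{equation}
The next lemma is a Gaussian version of the operator valued inequalities of Haagerup and Pisier \cite{HP}.

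\begin{lem}\label{chaos}
Let $Q$ be a Hermitian operator on $\bC^{2m}\otimes\bC^d$, and let $\widehat Q=\sum_{\alpha,\beta}(\ov{z_\alpha}z_\beta-\delta_{\alpha\beta})Q_{\alpha\beta}$. For every $\bC^d$-valued polynomial $f$ of degree at most $D$ and every integer $p\ge1$,
\[
\|\widehat Qf\|_2\le(4D+2)\tn Q\,\|f\|_2,\qquad \|\widehat Q\|_{2p}\le 8p\,d^{1/2p}\tn Q .
\]
\end{lem}
\begin{proof}
By \eqref{ccr},
\[
\widehat Q=\sum Q_{\alpha\beta}c_\beta^*c_\alpha+\sum Q_{\alpha\beta}c_{\alpha'}^*c_{\beta'}+\sum Q_{\alpha\beta}c_\alpha c_{\beta'}+\sum Q_{\alpha\beta}c_{\alpha'}^*c_\beta^* .
\]
The first two sums preserve the polynomials of degree at most $D$. Moving $c^*$ across the inner product shows that their norms there are at most $D\|Q^\Gamma\|$ and $D\|Q\|$. The third sum is the product of the row $(Q_{\alpha\beta})$, of norm $r_1(Q)$, and the column $(c_\alpha c_{\beta'})$, of norm at most $D$. The fourth is the adjoint of the third, so it has norm at most $(D+2)r_1(Q)$. This gives the first inequality. Iterating it and summing over an orthonormal basis, we get $\bE\Tr\widehat Q^{2p}=\sum_e\|\widehat Q^pe\|_2^2\le d\,(8p\tn Q)^{2p}$.
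\end{proof}

Put $\cL=\bC^{2m}\otimes\cH=(\cK\otimes\cH)\oplus(\cK\otimes\cH)$ and
\[
X=z^*\otimes I:\cL\to\cH,\qquad\text{so that }\bE X^*X=I.
\]
A function $F$ of $x$ with Hermitian values in $B(\cH)$ will be called \emph{invariant} if it has finite moments and $F(e^{i\theta}x)=F(x)$ for all $\theta$. For such $F$ let $\cM F=\bE\,xx^*\otimes F$. Then
\begin{equation}\label{M}
\bE X^*FX=\cM F\oplus(\cM F)^\Gamma,\qquad\text{and}\qquad F\ge0\ \Longrightarrow\ \cM F\in\bS .
\end{equation}
Averaging random product vectors is a familiar source of separable operators; see e.g.\ \cite{VT}.

Let $\cQ$ be the real space of polynomials
\[
S=T+\widetilde E,\qquad \widetilde E=\sum_{i,j}(\ov{x_i}x_j-\delta_{ij})E_{ij},
\]
where $T\in B(\cH)$ and $E\in B(\cK\otimes\cH)$ are Hermitian. We give it the norm $\tn S=\max\{\|T\|,\tn E\}$. The functions $\ov{x_i}x_j-\delta_{ij}$ are orthonormal and have mean zero, so $\cM S=I\otimes T+E$. Lemma \ref{chaos} applied to $E\oplus0$ gives
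\begin{equation}\label{mult}
\|Sf\|_2\le(4D+3)\tn S\,\|f\|_2\qquad(\deg f\le D).
\end{equation}
For Hermitian $Q$ on $\cL$ we have $XQX^*=\Tr_1Q+\widehat Q$. In particular,
\begin{equation}\label{XPX}
X(P_1\oplus P_2)X^*=\Tr_1(P_1+P_2)+\widetilde{P_1}+\widetilde{P_2^\Gamma}\in\cQ .
\end{equation}
For invariant $F$ define $\cP F=T+\widetilde E$, where $T=\bE F$ and $E=\cM F-I\otimes T$. Then $\cP$ is the orthogonal projection onto $\cQ$, and $\cM\cP F=\cM F$.

\begin{lem}\label{proj}
If $F$ is invariant, then $\tn{\cP F}\le\sup_{|e|=1}\|Fe\|_2+\|\bE X^*FX\|$. In particular, $\tn{\cP F}\lesssim\|F\|_2$.
\end{lem}
\begin{proof}
By Bessel's inequality, $\|T\|$ and $r_1(E)$ are bounded by the supremum. By \eqref{M}, $u(E)\le\|T\|+\|\bE X^*FX\|$. Finally, $|\bE\la X\xi,FX\xi\ra|\le\|F\|_2\|X\xi\|_4^2\lesssim\|F\|_2|\xi|^2$.
\end{proof}

\section{Dimension-free results}
\subsection{Separability criteria}
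To prove that $\rho$ is separable we look for $F\ge0$ with $\cM F=\rho$. The obvious solution, a quadratic polynomial, need not be positive. We look for the square of one instead. The resulting iteration is in the spirit of the proof of the noncommutative Khintchine inequality in \cite{HM}.

\begin{prop}\label{ball}
If $S_0\in\cQ$ and $\tn{S_0}\le1/200$, then $I+\cM S_0\in\bS$. In particular, $I+E\in\bS$ whenever $\max\{u(E),r_k(E)\}\le1/200$ for $k=1$ or for $k=2$.
\end{prop}
\begin{proof}
Write $S_1\circ S_2=\frac12(S_1S_2+S_2S_1)$. Lemma \ref{proj} and \eqref{mult} give
\[
\tn{\cP(S_1\circ S_2)}\le(3\cdot11+7\cdot7)\tn{S_1}\,\tn{S_2}=82\,\tn{S_1}\,\tn{S_2}.
\]
Hence $S\mapsto S_0-\frac14\cP(S^2)$ is a strict contraction of the ball $\tn S\le1/100$ into itself. Its fixed point satisfies $I+S_0=\cP\big((I+S/2)^2\big)$, and \eqref{M} applies. The case $k=2$ follows by exchanging the factors.
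\end{proof}

\begin{thm}\label{product}
If $E$ is Hermitian and $\|E\|_\HS\,u(E)\le10^{-6}$, then $I+E$ is separable.
\end{thm}
\begin{proof}
Let $E\neq0$ and $s^2=\|E\|_\HS\,u(E)$, so that $u(E)\le s\le10^{-3}$. Choose an orthonormal eigenbasis $(f_a)$ of $\Tr_1E^2$. Let $J$ be the set of indices whose eigenvalue exceeds $s^2$. Then $|J|\le\|E\|_\HS^2/s^2$. Put
\[
P=I\otimes\sum_{a\notin J}f_af_a^*,\qquad E_1=PEP,\qquad E_2=E-E_1.
\]
We have $u(E_1)\le s$ and $u(E_2)\le2s$. Since $E_1^2\le PE^2P$, also $r_1(E_1)\le s$. Writing $E=\sum E^{ab}\otimes f_af_b^*$, we get
\[
\Tr_2E_2^2\le\sum_{a\in J}\sum_bE^{ab}E^{ba}+\sum_{b\in J}\sum_aE^{ab}E^{ba}.
\]
Each inner sum is a diagonal block of the square of $E$ or of its partial transpose. Thus $r_2(E_2)^2\le2|J|u(E)^2\le2s^2$. By Proposition \ref{ball}, both $I+2E_1$ and $I+2E_2$ are separable, and so is their average.
\end{proof}

\subsection{A formula for an arbitrary positive map}
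\begin{thm}\label{form}
Every positive map $\phi:B(\cK)\to B(\cH)$ can be written as
\[
\phi(A)=\phi_1(A)+\phi_2(A)+\theta(A)B+B\,\theta(A^*)^*,
\]
where $\phi_1$ is completely positive, $\phi_2$ is completely copositive, $\theta$ is linear, $B\ge0$, and
$\|\cC_\theta\|_\HS\|B\|_\HS\le300\Tr\phi(I)$.
\end{thm}
\begin{proof}
Let $\rho$ be PPT with $r_1(\rho)\le1$. Let $P_1$ and $P_2$ be the parts of $\rho$ and $\rho^\Gamma$ corresponding to eigenvalues larger than $1$. Then $\Tr_1P_k\le I$ and $r_1(P_k)\le1$. By \eqref{XPX} and Lemma \ref{gamma}, the polynomial $S_0=\widetilde\rho-X(P_1\oplus P_2)X^*$ satisfies $\tn{S_0}\le3$. Proposition \ref{ball} and \eqref{M} give
\[
\rho+600I=(600I+\cM S_0)+\cM\big(X(P_1\oplus P_2)X^*\big)\in\bS .
\]
We may assume that $\Tr\phi(I)=1/600$. By homogeneity, $\Tr\cC_\phi\rho+r_1(\rho)\ge0$ for every PPT operator $\rho$. The minimax theorem gives a Hermitian $R$ such that $|\Tr RE|\le r_1(E)$ for all Hermitian $E$, and $\Tr(\cC_\phi-R)\rho\ge0$ for all PPT $\rho$. Hence $\cC_\phi-R$ is the Choi matrix of a decomposable map.

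Next, $2\Tr RE\le1+\max_\omega\Tr\big(E^2(I\otimes\omega)\big)$, where $\omega$ runs over the density matrices on $\cH$. The expression under the maximum is convex in $E$ and affine in $\omega$. By the minimax theorem again, one $\omega$ works for all $E$. Put $B=\omega^{1/2}$. Rescaling $E$ gives $|\Tr RE|\le\|E(I\otimes B)\|_\HS$. Therefore $R=Z(I\otimes B)+(I\otimes B)Z^*$ for some $Z$ with $\|Z\|_\HS\le1/2$. Define $\theta$ by $\cC_\theta=Z$.
\end{proof}

The decomposable part cannot be omitted. Without it, testing the identity map on $\bM_n(\bC)$ against its own Choi matrix would give $\|\cC_\theta\|_\HS\|B\|_\HS\ge n^{3/2}/2$.

\section{Exactness of the PPT criterion}
\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. Let $H$ be a Hermitian operator on $\bC^m\otimes\bC^n$, let $M=\max\{1,u(H)\}$, and assume that
\begin{equation}\label{flat}
\max\{r_1(H),r_2(H)\}\le\frac{c}{M\log(2mn)} .
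\end{equation}
Then $\rho=I+H$ is separable if and only if it is PPT.
\end{thm}

We will write $\rho=\cM\big(F_1+\Pi(I+S/2)^2\Pi\big)$. The positive function $F_1$ reproduces $\rho$ and $\rho^\Gamma$ exactly on the eigenvectors whose eigenvalues are far from $1$. The random projection $\Pi$ prevents the second term from disturbing these eigenvectors. The polynomial $S$ is then found as in Proposition \ref{ball}.

\begin{proof}
Assume that $\rho$ is PPT. Let $\varepsilon$ be the right-hand side of \eqref{flat}, and let $\tau\in(0,1)$ be an absolute constant to be fixed at the end. Put
\[
\ell=\lceil8+\log(2mn)\rceil,\qquad\kappa=2\varepsilon/\tau,\qquad\eta=\ell\kappa .
\]
Since $M\eta\lesssim c/\tau$, we may assume that $\eta$ is smaller than any given absolute constant. The constants hidden in $\lesssim$ do not depend on $\tau$ or $c$. By Lemma \ref{chaos} with $p=\ell$,
\begin{equation}\label{opS}
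\|S\|_8\lesssim\ell\,\tn S,\qquad S\in\cQ .
\end{equation}

Let $\mathbf H=H\oplus H^\Gamma$ and $\boldsymbol\rho=I+\mathbf H\ge0$ on $\cL$. Let $K$ be the spectral projection of $\mathbf H$ for the set $\{|t|>\tau\}$. Denote its range by $\cN$, and put $K^\perp=I-K$. From $K\le\tau^{-2}\mathbf H^2$ we get
\begin{equation}\label{K}
\|\Tr_1K\|\le\kappa^2,\qquad\|\Tr_2K\|\le\kappa^2 .
\end{equation}
Define
\[
V=X|_\cN,\qquad G=V^*V,\qquad\Omega=\{\|G-I\|\le\tfrac12\},\qquad\Pi=1_\Omega\,(I-VG^{-1}V^*).
\]
Thus $\Pi$ is an orthogonal projection and $\Pi V=0$. We have $X(e^{i\theta}x)=X(x)U_\theta$, where $U_\theta=e^{-i\theta}\oplus e^{i\theta}$ commutes with $\mathbf H$ and $K$. Hence $\Pi$ is invariant. Finally, let
\[
\cQ_0=\{S\in\cQ:\ (\bE X^*SX)K=0\}.
\]
We divide the argument into four observations.

\begin{step}\label{gram}
We have $\|G-I\|_8\lesssim\eta$ and $\Pr(\Omega^c)\lesssim\kappa^{16}$. If $g$ is an $\cN$-valued polynomial of degree at most $3$, then $\|(G-I)g\|_2\lesssim\kappa\|g\|_2$ and $\|Vg\|_2\lesssim\|g\|_2$.
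\end{step}
\begin{proof}
Write $V=\sum\ov{z_\alpha}V_\alpha$, where $V_\alpha=(e_\alpha^*\otimes I)|_\cN$. Then $\sum V_\alpha^*V_\alpha=I$ and $\sum V_\alpha V_\alpha^*=\Tr_1K$. So $G-I=\widehat Q$ with $Q_{\alpha\beta}=V_\beta^*V_\alpha$. By \eqref{K},
\[
\|Q^\Gamma\|=\Big\|\sum V_\alpha V_\alpha^*\Big\|\le\kappa^2,\qquad\Tr_1Q^2=\sum V_\beta^*V_\alpha V_\alpha^*V_\beta\le\kappa^2I .
\]
The bound on $\|Q\|$ uses the other partial trace; a similar estimate underlies \cite{BBH}. Let $g=\sum e_\alpha\otimes g_\alpha$, and regard $g$ as the matrix with columns $g_\alpha$ in an orthonormal basis of $\cN$. For an orthonormal basis $(f_b)$ of $\cH$ let $L_b=(I\otimes f_b^*)|_\cN$. Then $\sum L_bL_b^*=\Tr_2K$ and $(L_bg)_{\beta\alpha}=\la f_b,V_\beta g_\alpha\ra$. Therefore
\[
\la g,Qg\ra=\sum_{\alpha,\beta}\la V_\beta g_\alpha,V_\alpha g_\beta\ra=\sum_b\Tr\big(\ov{L_b}\,\ov g\,L_b\,g\big)=\sum_b\Tr\big((\ov gL_b)(g\ov{L_b})\big).
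\]
The modulus of this is at most $\sum_b\|\ov gL_b\|_\HS^2\le\kappa^2|g|^2$. Hence $\tn Q\le\kappa$.

The norm estimates follow from Lemma \ref{chaos} and $\|Vg\|_2^2=\bE\la g,Gg\ra$. Since $\dim\cN\le e^\ell$, Markov's inequality with exponent $2\ell$ gives, for $\eta\le1/60$,
\[
\Pr(\Omega^c)\le(30\ell\kappa)^{2\ell}\le(30\ell\kappa)^{16}\,2^{16-2\ell}\lesssim\kappa^{16}.\qedhere
\]
\end{proof}

\begin{step}\label{almost}
Let $e\in\cH$, $\xi\in\cN^\perp$ and $S\in\cQ_0$ have norm at most $1$. If $f$ is one of the polynomials $e$, $X\xi$, $Se$, then $\|V^*f\|_2\lesssim\kappa$ and
\[
\Pi f=f+p+q,\qquad\|p\|_2\lesssim\kappa,\qquad\|q\|_4\lesssim\kappa^2,
\]
where $p$ is a polynomial of degree at most $4$.
\end{step}
\begin{proof}
In each case $\deg f\le2$ and $\|f\|_2\lesssim1$. By \eqref{ccr},
\[
V^*f=\sum_\alpha V_\alpha^*c_\alpha^*f+K\sum_\alpha e_\alpha\otimes c_{\alpha'}f .
\]
The operator in the first term is the adjoint of $\sum V_\alpha c_\alpha$. By \eqref{K}, this has norm at most $\sqrt3\,\kappa$ on polynomials of degree at most $3$.

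The second term is $0$ for $f=e$, and it is $K\xi=0$ for $f=X\xi$. For $f=Se$ with $S=T+\widetilde E$, it equals $K(E\oplus E^\Gamma)(z\otimes e)$. The condition $S\in\cQ_0$ says that $K(E\oplus E^\Gamma)=-K(I\otimes T)$. So this term is $-V^*Te$, which is covered by the first case. Thus $\|V^*f\|_2\lesssim\kappa$.

Put $p=-VV^*f$. Then $\|p\|_2\lesssim\kappa$. On $\Omega$ we have $q=VG^{-1}(G-I)V^*f$ and $\|VG^{-1}\|\le\sqrt2$. Outside $\Omega$ we have $q=-f-p$. Observation \ref{gram} and hypercontractivity give
\[
\|q\|_4\le\sqrt2\,\|(G-I)V^*f\|_4+\Pr(\Omega^c)^{1/8}\|f+p\|_8\lesssim\kappa^2 .\qedhere
\]
\end{proof}

\begin{step}\label{maps}
The maps $\mathcal TS=\cP(\Pi S\Pi)$ and $\mathcal B(S_1,S_2)=\cP(\Pi(S_1\circ S_2)\Pi)$ take values in $\cQ_0$. There is an absolute constant $C_0\ge1$ such that, on $\cQ_0$,
\[
\tn{\mathcal TS-S}\le C_0\kappa\,\tn S,\qquad\tn{\mathcal B(S_1,S_2)}\le C_0\tn{S_1}\,\tn{S_2}.
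\]
\end{step}
\begin{proof}
The first claim follows from $\Pi XK=0$, \eqref{M} and $\cM\cP=\cM$. For the estimates, let $S,S_1,S_2$ have norm at most $1$. We apply Lemma \ref{proj}. For $f$ as in Observation \ref{almost}, \eqref{mult} and \eqref{opS} give
\begin{equation}\label{Sf}
\|\Pi f-f\|_2\lesssim\kappa,\qquad\|S(\Pi f-f)\|_2\lesssim\kappa+\ell\kappa^2\lesssim\kappa .
\end{equation}
Hence $(\Pi S\Pi-S)e=\Pi S(\Pi e-e)+(\Pi Se-Se)$ has $L^2$ norm $\lesssim\kappa$.

For a unit vector $\xi\in\cL$ put $f=XK^\perp\xi$. Then $\Pi X\xi=\Pi f$. Also $\bE\la X\xi,SX\xi\ra=\bE\la f,Sf\ra$, because $S\in\cQ_0$. By \eqref{Sf},
\[
|\bE\la X\xi,(\Pi S\Pi-S)X\xi\ra|=|\bE\la\Pi f,S\Pi f\ra-\bE\la f,Sf\ra|\lesssim\kappa .
\]
This proves the bound for $\mathcal T$.

For $\mathcal B$, note that $\|S_k\Pi X\xi\|_2\lesssim1$ by \eqref{Sf}. Moreover, with $\Pi e=e+p+q$,
\[
\|S_1S_2\Pi e\|_2\le\|S_1S_2(e+p)\|_2+\|S_1\|_8\|S_2\|_8\|q\|_4\lesssim1+\eta^2 ,
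\]
and likewise for $S_2S_1$.
\end{proof}

\begin{step}\label{big}
There is an invariant function $F_1\ge0$ such that
\[
(\bE X^*F_1X)K=\boldsymbol\rho K,\qquad\|F_1+\Pi-I-X\mathbf HKX^*\|_2\lesssim M\eta .
\]
\end{step}
\begin{proof}
Let $\Delta=1_\Omega VG^{-1}-V$. It equals $-VG^{-1}(G-I)$ on $\Omega$ and $-V$ elsewhere. Also $|\Delta^*e|\le|V^*e|$ everywhere. So, for unit vectors $g\in\cN$ and $e\in\cH$, Observations \ref{gram} and \ref{almost} give
\begin{equation}\label{Delta}
\|\Delta\|_4\lesssim\eta,\qquad\|\Delta g\|_2\lesssim\kappa,\qquad\|\Delta^*e\|_2\lesssim\kappa .
\end{equation}

On operators $Z:\cN\to\cL$ consider the norm $\nu(Z)=\max\{\|Z\|,\|\Tr_1ZZ^*\|^{1/2}\}$. By Lemma \ref{gamma}, $\tn{ZZ^*}\le\nu(Z)^2$. Since $XZZ^*X^*=\Tr_1ZZ^*+\widehat{ZZ^*}$, Lemma \ref{chaos} gives
\begin{equation}\label{XZ}
\|XZ\|_4\lesssim\sqrt\ell\,\nu(Z).
\end{equation}
For a random operator $R:\cN\to\cH$ we have
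\begin{equation}\label{nu}
\nu(K^\perp\bE X^*R)\le2\max\Big\{\sup_{|g|=1}\|Rg\|_2,\ \sup_{|e|=1}\|R^*e\|_2\Big\}.
\end{equation}
Indeed, Bessel's inequality bounds $\nu(\bE X^*R)$ by the maximum, and $\nu(KZ)\le\|Z\|$ for every $Z$ by \eqref{K}.

For $Z:\cN\to\cN^\perp$ put $\mathcal AZ=K^\perp\bE X^*(\Pi-I)XZ$. For $R=(\Pi-I)XZ$, Observation \ref{almost} and \eqref{XZ} give
\[
\|Rg\|_2\lesssim\kappa\|Z\|,\qquad\|R^*e\|_2\le\|XZ\|_4\|\Pi e-e\|_4\lesssim\eta\,\nu(Z).
\]
So $\nu(\mathcal AZ)\le\frac12\nu(Z)$ for small $\eta$. Hence the equation
\begin{equation}\label{Zeq}
Z+\mathcal AZ=-K^\perp\bE X^*\Delta
\end{equation}
has a unique solution $Z:\cN\to\cN^\perp$. By \eqref{Delta} and \eqref{nu}, $\nu(Z)\lesssim\kappa$. The equation is preserved under conjugation by $U_\theta$, so $U_\theta Z=ZU_\theta$.

Now define
\[
Y=1_\Omega VG^{-1}+\Pi XZ,\qquad F_1=\Pr(\Omega)^{-1}\,Y(\boldsymbol\rho|_\cN)Y^* .
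\]
The function $F_1$ is invariant. It is positive because $\rho$ is PPT. We have $V^*Y=1_\Omega I$, and \eqref{Zeq} says that $K^\perp\bE X^*Y=0$. Thus $\bE X^*Y$ is $\Pr(\Omega)$ times the inclusion of $\cN$ into $\cL$. Since $Y$ vanishes outside $\Omega$, we get $\bE X^*F_1V=\boldsymbol\rho|_\cN$. This is the first claim.

By \eqref{Delta} and \eqref{XZ}, $\|Y-V\|_4\lesssim\eta$. Since $\|V\|_4\lesssim1$ and $\|\boldsymbol\rho\|\le2M$, it follows that $\|F_1-X\boldsymbol\rho KX^*\|_2\lesssim M\eta$. Moreover,
\[
\Pi-I+XKX^*=-\Delta V^*-1_{\Omega^c}I
\]
has $L^2$ norm $\lesssim\eta$. Adding the two estimates gives the second claim.
\end{proof}

We can now finish the proof. Put
\[
S_0=I+\widetilde H-\cP(F_1+\Pi).
\]
Then $(\bE X^*S_0X)K=\boldsymbol\rho K-\boldsymbol\rho K=0$, so $S_0\in\cQ_0$.

Write $\mathbf HK=P_1\oplus P_2$. By \eqref{XPX},
\[
\widetilde H-X\mathbf HKX^*=-\Tr_1(P_1+P_2)+\widetilde E,\qquad E=H-P_1-P_2^\Gamma .
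\]
The definition of $K$ gives
\[
\|H-P_1\|\le\tau,\qquad\|H^\Gamma-P_2\|\le\tau,\qquad r_1(P_k)\le\varepsilon,\qquad\|\Tr_1|P_k|\,\|\le\varepsilon^2/\tau\le\kappa.
\]
So $r_1(E)\le3\varepsilon\le2\kappa$, and $u(E)\le\tau+\kappa$ by Lemma \ref{gamma}. Together with Observation \ref{big} and Lemma \ref{proj}, this yields
\[
\tn{S_0}\le\tau+C_1M\eta
\]
for an absolute constant $C_1$.

Fix $\tau=1/(8C_0)$. Then choose $c$ so small that the earlier requirements on $\eta$ hold, $C_1M\eta\le\tau$ and $C_0\kappa\le1/4$. By Observation \ref{maps}, the map
\[
S\mapsto S_0+(S-\mathcal TS)-\tfrac14\mathcal B(S,S)
\]
sends the ball $\{S\in\cQ_0:\tn S\le4\tau\}$ into itself, with Lipschitz constant at most $1/2$. Its fixed point satisfies $S_0=\cP\big(\Pi(S+S^2/4)\Pi\big)$. In other words,
\[
I+\widetilde H=\cP\big(F_1+\Pi(I+S/2)^2\Pi\big).
\]
Applying $\cM$ and \eqref{M}, we conclude that $\rho\in\bS$.
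\end{proof}

For $m=n$, a Gurvits--Barnum ball \cite{GB} contains all $I+H$ with $\|H\|\le1/n$, and every larger operator norm ball contains entangled Werner states. The PPT criterion remains exact much further out.

\begin{cor}
There is $c>0$ such that every PPT operator $I+H$ on $\bC^n\otimes\bC^n$ with $\|H\|\le c\,n^{-3/4}(\log2n)^{-1/2}$ is separable.
\end{cor}
\begin{proof}
We have $r_k(H)\le\sqrt n\,\|H\|$, and $u(H)\le n\|H\|$ by Lemma \ref{gamma}. Hence \eqref{flat} holds.
\end{proof}

The following example, of the kind used in \cite{ASY}, shows that the right-hand side of \eqref{flat} cannot be replaced by a large constant, even when $M=1$.

\begin{example}\label{gue}
Let $Z$ be a standard Gaussian vector in the Hilbert--Schmidt space of Hermitian operators on $\bC^n\otimes\bC^n$. Then $Z^\Gamma$ has the same law as $Z$. For an absolute constant $A$ and large $n$, the event $\mathcal G$ that
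\[
u(Z)\le3n,\qquad\Tr Z^2\ge n^4/2,\qquad\sup_{|a|=|b|=1}|\la a\otimes b,Z(a\otimes b)\ra|\le A\sqrt n
\]
has probability at least $1/2$. The first two bounds are standard \cite{ABMB}. The third follows from a union bound over $\frac14$-nets in both spheres, since each inner product is a standard normal variable.

Put $t=25An^{-3/2}$ and $\rho=I+tZ$. On $\mathcal G$, for large $n$, we have $u(tZ)\le1$ and $r_k(tZ)\le75A$. In particular, $\rho$ is PPT. The operator $W=A\sqrt n\,I-Z$ is nonnegative on $\bS$. Since $|\Tr Z|\le An^{5/2}$, we have $\Tr W\le2An^{5/2}$ and $\Tr WZ\le-n^4/4$. Hence $\Tr W(\rho+2I)<0$. Thus $\rho$, and even $\rho+2I$, is entangled.
\end{example}

\section{Applications}
\subsection{The number of positive maps needed to detect entanglement}
Following \cite{AS}, we call a state $\rho$ on $\bC^n\otimes\bC^n$ \emph{robustly entangled} if $\rho+I/n^2\notin\bS$. A positive map $\phi$ \emph{detects} $\rho$ if $(\id\otimes\phi)(\rho)$ is not positive.

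\begin{thm}\label{number}
Let $N(n)$ be the least size of a family of positive maps $\bM_n(\bC)\to\bM_n(\bC)$ which detects all robustly entangled states. There is $c>0$ such that, for all large $n$,
\[
\exp(cn^4)\le N(n)\le14^{n^4}.
\]
The lower bound also holds for maps $\bM_n(\bC)\to\bM_k(\bC)$ with $k\le cn^3$.
\end{thm}
\begin{proof}
We use the notation of Example \ref{gue}. On $\mathcal G$ we have $\Tr\rho\le2n^2$, so the state $\rho/\Tr\rho$ is robustly entangled.

Let $\phi:\bM_n(\bC)\to\bM_k(\bC)$ be positive. After compressing to the support of $\phi(I)$ and conjugating by $\phi(I)^{-1/2}$, we may assume that $\phi$ is unital. If $\phi$ detects $\rho$, then $\|(\id\otimes\phi)(Z)\|>1/t$. Fix a $\frac14$-net in the unit sphere of $\bC^n\otimes\bC^k$ with at most $9^{2nk}$ points. Then for some point $\xi$ of the net and some sign,
\begin{equation}\label{event}
\pm\la\xi,(\id\otimes\phi)(Z)\xi\ra>1/(2t).
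\end{equation}

Fix $\xi$ and the sign, and let $\mathcal F$ be the intersection of this event with $\mathcal G$. Suppose that $\Pr(\mathcal F)>0$, and put $Z_0=\bE(Z\mid\mathcal F)$. By convexity, $Z_0$ satisfies \eqref{event} and $u(Z_0)\le3n$. So one of the operators $I\pm2tZ_0$ is not separable. Theorem \ref{product} gives $12nt^2\|Z_0\|_\HS>10^{-6}$, that is, $\|Z_0\|_\HS\ge c_1n^2$ with an absolute $c_1>0$. By Jensen's inequality,
\[
\Pr(\mathcal F)\exp\|Z_0\|_\HS^2\le\bE\exp\Tr(Z_0Z)=\exp\big(\tfrac12\|Z_0\|_\HS^2\big).
\]
Thus $\Pr(\mathcal F)\le\exp(-c_1^2n^4/2)$. If $N$ maps detect all robustly entangled states, then
\[
1/2\le\Pr(\mathcal G)\le2N\,9^{2nk}\exp(-c_1^2n^4/2).
\]
This proves the lower bound.

The upper bound is a standard volume argument. Let $L$ be the set of operators $W-I/n^2$, where $W$ is nonnegative on $\bS$ and $\Tr W=1$. It is a convex body of dimension $D=n^4-1$. By local unitary invariance its centroid is $0$. Hence $L_0=L\cap(-L)$ satisfies $\vol L_0\ge2^{-D}\vol L$ \cite{MP}.

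Take a maximal set $\Lambda\subset L$ for which the translates $\lambda+L_0/6$ are disjoint. Then $|\Lambda|\le14^D$ and $L\subset\Lambda+L/3$. So $\min_\Lambda f\le\frac23\min_Lf$ for every linear functional $f$. If $\sigma$ is robustly entangled and $f=\Tr(\sigma\,\cdot)$, then $\min_Lf<-2/n^2$. Therefore $\Tr\sigma(\lambda+I/n^2)<0$ for some $\lambda\in\Lambda$. The positive map associated with this witness detects $\sigma$ \cite{HHH}.
\end{proof}

\subsection{Separability from spectrum}
A state $\rho$ is \emph{absolutely separable} (respectively \emph{absolutely PPT}) if $U\rho U^*$ is separable (respectively PPT) for every unitary $U$. For $m=n$, let $\mathrm{ASEP}_n\subset\mathrm{APPT}_n$ be the corresponding sets of spectra. They are permutation invariant convex bodies in the probability simplex of $\mathbb R^{n^2}$.

\begin{thm}\label{abs}
There are absolute constants $c,C>0$ such that the following hold for $2\le m\le n$.
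\begin{enumerate}
\item A state $\rho$ on $\bC^m\otimes\bC^n$ with $\|mn\rho-I\|\le c/(\sqrt n\log n)$ is absolutely separable if and only if it is absolutely PPT.
\item $\displaystyle\frac{\vol(\mathrm{ASEP}_n)}{\vol(\mathrm{APPT}_n)}\ge1-Cn^2\exp\Big(-\frac{c\sqrt n}{\log n}\Big)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $\rho$ be absolutely PPT and $H=mn\rho-I$, where $\|H\|\le 1$. The assumptions are unitarily invariant, so it is enough to show that $\rho$ is separable.

Let $\psi$ be a unit vector with Schmidt coefficients $s_i$. In a suitable product basis $(e_{ij})$ we have $(\psi\psi^*)^\Gamma=D+O$, where
\[
D=\sum_is_i^2e_{ii}^{}e_{ii}^*,\qquad O=\sum_{i\ne j}s_is_je_{ji}^{}e_{ij}^*.
\]
Changing the sign of $e_{ij}$ for $i>j$ turns $D+O$ into $D-O$. Since $\rho$ is absolutely PPT, $\Tr H(D-O)\ge-1$. Therefore
\[
-1\le\la\psi,H^\Gamma\psi\ra=2\Tr HD-\Tr H(D-O)\le3 .
\]
So $u(H)\le3$. As $r_k(H)\le\sqrt n\,\|H\|$, Theorem \ref{main} applies.

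(2) Let $\lambda\in\mathrm{APPT}_n$ and $h_i=n^2\lambda_i-1$. Let $\sigma_j$ be the sum of the $j$ largest numbers $h_i$. The flip operator is nonnegative on PPT operators. It has $k=n(n-1)/2$ eigenvalues $-1$, and its other eigenvalues are $1$. Pairing the negative ones with the largest $h_i$ gives $\sigma_k\le n/2$.

The sequence $\sigma_j$ is concave, vanishes at $0$ and $n^2$, and has maximum $\frac12\sum|h_i|$. Since $\frac14\le k/n^2\le\frac12$, we get $\sigma_k\ge\frac18\sum|h_i|$. Thus $\sum|h_i|\le4n$.

Now let $\lambda$ be uniformly distributed on $\mathrm{APPT}_n$. By symmetry, $\bE|h_i|\le4/n$. Borell's lemma \cite{Bo} states that a linear functional $f$ of a uniform point in a convex body satisfies $\Pr(|f|>s\,\bE|f|)\le Ce^{-c's}$ with absolute constants. Hence
\[
\Pr\big(\max_i|h_i|>r\big)\le Cn^2e^{-c'rn/4}.
\]
Take for $r$ the radius from part (1), and decrease $c$ if necessary.
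\end{proof}

\section{Final remarks}
We do not know whether the logarithm or the factor $M$ in \eqref{flat} is necessary. The logarithm comes from bounding the operator norms of Gaussian polynomials, and $M$ enters only in Observation \ref{big}. If both could be removed, the PPT criterion on $\bC^n\otimes\bC^n$ would be exact on the whole ball $\|H\|\le c/\sqrt n$. By Example \ref{gue}, this radius would have the optimal order.

Theorem \ref{abs} leaves open the spectra in which some eigenvalue has a large relative deviation from $1/mn$. For such spectra the deviation can be concentrated on small subspaces of both factors. There \eqref{flat} fails, and low-dimensional nondecomposable maps such as those of \cite{Ch,MR} have to be taken into account.

\end{document}
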